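# Webs and reconstruction for quantum groups of all Lie types

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra $\mathfrak g$, and $q$ not a root of unity, we give an explicit finite presentation of the ribbon category generated by the fundamental representations of $U_q(\mathfrak g)$. This solves Kuperberg's presentation problem uniformly, including the previously open types $D_n,E_6,E_7,E_8,F_4$. We also prove that every semisimple ribbon category with the fusion rules of $\mathfrak g$ is a twist of $\operatorname{Rep}U_q(\mathfrak g)$. This is the ribbon form of the Kazhdan–Wenzl theorem in all types.

## 1. Introduction

### Previous results

Let $\mathbf{Fund}(\mathfrak g)$ be the full subcategory of $\mathbf{Rep}=\operatorname{Rep}U_q(\mathfrak g)$ on the tensor products of fundamental representations. Kuperberg [Ku] asked for a presentation of this category by generators and relations, and gave one in rank at most 2. Presentations were then found:

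- in type $A$ by Cautis, Kamnitzer and Morrison [CKM];
- in type $C$ by Bodish, Elias, Rose and Tatham [BERT];
- in type $B$, in July 2026, by Bodish, Elias and Rose [BER].

In the other types only partial results were available. Bodish and Wu [BW] treated orthogonal groups without spin representations. McNamara and Savage introduced the spin Brauer category [MS1] and its quantum version [MS2], and suggested them as an approach to webs of types $B$ and $D$. They constructed full functors to representations, but not generators for the kernels. There is a similar fullness result for $F_4$ [GSZ]. As noted in [BER], even the web category of $\mathfrak{so}_8$ had not appeared. A uniform presentation was known for crystals, that is, at $q=0$ [AHT].

A related problem is to recognise $\mathbf{Rep}$ from its fusion rules. Kazhdan and Wenzl [KW] solved this in type $A$, without assuming a braiding. For ribbon categories it was solved for $O(N)$ and $Sp(N)$ by Tuba and Wenzl [TW], for $SO(N)$ by Copeland [Co], and for $G_2$ by Martirosyan and Wenzl [MW]. To my knowledge it was open for general spin groups and for $F_4,E_6,E_7,E_8$.

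### New results

Section 2 defines a braided category $\mathbf{Web}(\mathfrak g)$ by finitely many generators and five families of relations. All coefficients are given by closed formulas.

**Theorem A.** *Let $\mathfrak g$ be any simple Lie algebra. Over a field of characteristic zero, with $q$ not a root of unity, there is an equivalence of ribbon categories $\mathbf{Web}(\mathfrak g)\simeq\mathbf{Fund}(\mathfrak g)$.*

Let $\Lambda\supset\Lambda_r$ be the weight and root lattices. A quadratic form $\gamma:\Lambda/\Lambda_r\to\mathbb C^\times$ defines a pointed braided category with simple objects $\delta_\lambda$ [JS]. Write $\mathbf{Rep}^\gamma$ for the subcategory of its product with $\mathbf{Rep}$ spanned by the objects $L(\lambda)\boxtimes\delta_\lambda$.

**Theorem B.** *Let $\mathcal C$ be a semisimple $\mathbb C$-linear ribbon category whose simple objects $P_\lambda$ are indexed by the dominant weights of $\mathfrak g$ and obey the tensor product rules of $\mathfrak g$. Then there is a braided equivalence $\mathcal C\simeq(\operatorname{Rep}U_q(\mathfrak g))^\gamma$ preserving the labels, for some $\gamma$ and some $q$. Either $q$ is not a root of unity, or $q=1$, in which case $\operatorname{Rep}U_q(\mathfrak g)$ means $\operatorname{Rep}\mathfrak g$.*

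Our presentation has crossings and vertices of higher valence among its generators. In types $A,B,C$ it is less economical than the known trivalent presentations. We do not treat roots of unity or rotation-invariant web bases.

### Method

The relations prescribe the tensor product of *two* fundamental objects. Section 4 shows that this forces all fusion rules, because the logarithm of the twist is a second-order differential operator on the Grothendieck ring. This combines Vafa's determinant argument [V] with an idea used to compute characters in [FGP].

Section 5 builds a fibre functor from stable multiplicity spaces, following the idea of Kazhdan and Lusztig [KL]; see also [NT]. The new point is that these spaces stabilise in an abstract category, where no underlying vector spaces are given. We then read the quantum group off the braiding, as in [FRT].

## 2. The web category

### 2.1 Conventions

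Let $I$ be the set of Dynkin nodes, with a fixed total order. Write $\alpha_i$ for the simple roots, $\omega_i$ for the fundamental weights, $\Lambda^+$ for the dominant weights, and $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. Short roots have $(\alpha,\alpha)=2$. We write $\mu<\lambda$ if $\lambda-\mu$ is a nonzero sum of simple roots. Define $i^*$ by $\omega_{i^*}=-w_0\omega_i$.

Choose $\ell\geq1$ with $\ell(\Lambda,\Lambda)\subset\mathbb Z$. Let $\Bbbk$ be a field of characteristic zero, and fix $q^{1/\ell}\in\Bbbk^\times$, not a root of unity. Put
$$q_i=q^{(\alpha_i,\alpha_i)/2},\qquad \kappa(\lambda)=(\lambda,\lambda+2\rho),\qquad t_\lambda=q^{\kappa(\lambda)},\qquad d_\lambda=\prod_{\alpha>0}\frac{q^{(\lambda+\rho,\alpha)}-q^{-(\lambda+\rho,\alpha)}}{q^{(\rho,\alpha)}-q^{-(\rho,\alpha)}}.$$
For dominant $\nu<\lambda$ we have $\kappa(\nu)<\kappa(\lambda)$, so $t_\nu\ne t_\lambda$. For dominant $\lambda\neq0$ we have $t_\lambda\ne1$.

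We use the coproduct
$$\Delta E_i=E_i\otimes K_i+1\otimes E_i,\qquad \Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i,\tag{1}$$
where $K_i$ acts in weight $\mu$ by $q^{(\alpha_i,\mu)}$.

The category $\mathbf{Rep}$ of finite-dimensional type 1 modules is semisimple, and its simple objects $L(\lambda)$ have the classical characters [J]. It is ribbon, and $L(\lambda)$ has twist $t_\lambda$ and dimension $d_\lambda$. If $v_\lambda$ is a highest weight vector and $x$ has weight $\mu$, the braiding satisfies $c(v_\lambda\otimes x)=q^{(\lambda,\mu)}x\otimes v_\lambda$. Write $L_i=L(\omega_i)$ and $v_i=v_{\omega_i}$.

We use the standard quantum form of the Parthasarathy–Ranga Rao–Varadarajan formula [PRV]. If we write $y(v_{\lambda+\mu})=v_\lambda\otimes x_y+\cdots$, then $y\mapsto x_y$ is an isomorphism
$$\operatorname{Hom}(L(\lambda+\mu),L(\lambda)\otimes M)\cong\{x\in M_\mu:E_k^{\lambda_k+1}x=0\text{ for all }k\}.\tag{2}$$
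In particular, this multiplicity is at most $\dim M_\mu$, with equality when all $\lambda_k$ are large.

A braided category is *balanced* if it has a natural automorphism $\theta$ with $\theta_{X\otimes Y}=c_{Y,X}c_{X,Y}(\theta_X\otimes\theta_Y)$. The hexagon axioms then give the *lantern identity*
$$\theta_{X\otimes Y\otimes Z}\,(\theta_X\otimes\theta_Y\otimes\theta_Z)=\theta_{12}\,\theta_{13}\,\theta_{23}.\tag{3}$$
Here $\theta_{12}=\theta_{X\otimes Y}\otimes1$, $\theta_{23}=1\otimes\theta_{Y\otimes Z}$, and $\theta_{13}$ is conjugate to $\theta_{X\otimes Z}\otimes1_Y$ by a crossing.

### 2.2 Labels for the vertices

For a word $s=k_1\cdots k_n$ in $I$, put $F_s=F_{k_n}\cdots F_{k_1}$ and $\beta(s)=\sum_a\alpha_{k_a}$. For $i\le j$, choose a set $S_{ij}$ of nonempty words such that $v_j$ and the $F_sv_j$, for $s\in S_{ij}$, give a basis of
$$L_j\Big/\sum_kF_k^{\delta_{ik}+1}L_j.\tag{4}$$
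For $s\in S_{ij}$, put $\nu(s)=\omega_i+\omega_j-\beta(s)$. The contravariant form identifies the weight spaces of (4) with the duals of the spaces (2) for $\lambda=\omega_i$ and $M=L_j$. Hence each $\nu(s)$ is dominant, and
$$L_i\otimes L_j\cong L(\omega_i+\omega_j)\oplus\bigoplus_{s\in S_{ij}}L(\nu(s)).\tag{5}$$

Any choice of the $S_{ij}$ will do. Here is a combinatorial one. Fix a reduced word $l_1\cdots l_N$ for $w_0$. For each non-highest element $b$ of the crystal $B(\omega_j)$ with $\varepsilon_k(b)\le\delta_{ik}$ for all $k$, take $F_s=F_{l_1}^{a_1}\cdots F_{l_N}^{a_N}$, where $(a_1,\dots,a_N)$ is the string parametrisation of $b$. This works because the global basis vectors of these $b$, together with $v_j$, give a basis of (4), and string monomials are triangular in the global basis [Ka, Li].

### 2.3 Generators

The objects of $\mathbf{Web}(\mathfrak g)$ are the words $w=i_1\cdots i_n$ in $I$. The weight of $w$ is $\operatorname{wt}w=\sum_a\omega_{i_a}$. Let $[\lambda]$ be the weakly increasing word of weight $\lambda$.

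As a strict $\Bbbk$-linear braided category, $\mathbf{Web}(\mathfrak g)$ is generated by *vertices*
$$y_s:[\nu(s)]\to ij,\qquad y^s:ij\to[\nu(s)]\qquad(i\le j,\ s\in S_{ij}).$$
"Braided" means that we also have invertible crossings $c_{ij}$, subject to the finitely many relations that slide a strand past a crossing or a vertex.

A one-letter word $k$ occurs in $S_{ij}$ exactly when $i=j=k$. We write $m_k=y^k:kk\to[2\omega_k-\alpha_k]$.

The relations use three abbreviations.

**Twists.** For $w=i_1\cdots i_n$, let $\theta_w$ be the positive full twist braid on $w$, multiplied by $\prod_at_{\omega_{i_a}}$.

**Clasps.** For $w$ of weight $\lambda$, put
$$p_w=f_\lambda(\theta_w),\qquad f_\lambda(x)=\prod_{t\in T_\lambda}\frac{x-t}{t_\lambda-t},\qquad T_\lambda=\{t_\nu:\nu\in\Lambda^+,\ \nu<\lambda\}.$$
A *normalised braid* is a composite of the crossings $\bar c_{ij}=q^{-(\omega_i,\omega_j)}c_{ij}$ and their inverses. If $w$ and $w'$ have equal weight, $p:w\to w'$ denotes $p_w$ followed by the shortest positive normalised braid from $w$ to $w'$.

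**Ladders.** If $\lambda\in\Lambda^+$ and $\lambda_k>0$, define the *rung*
$$r_{\lambda,k}:\ [\lambda]\,k\xrightarrow{p\otimes1}[\lambda-\omega_k]\,k\,k\xrightarrow{1\otimes m_k}[\lambda-\omega_k][2\omega_k-\alpha_k]\xrightarrow{p}[\lambda+\omega_k-\alpha_k].$$
For $s\in S_{ij}$, the *ladder*
$$\mathcal L_s:j\,s\to[\omega_j+\operatorname{wt}s-\beta(s)]$$
starts from $j=[\omega_j]$ and absorbs the letters of $s$ from left to right, using one rung for each letter. Lemma 3.1 shows that all these rungs are defined.

### 2.4 Relations

For $i\le j$ and $s,s'\in S_{ij}$, impose the following.

**(W1) Twist.**
$$\theta y_s=t_{\nu(s)}y_s=y_s\theta,\qquad \theta y^s=t_{\nu(s)}y^s=y^s\theta.$$

**(W2) Bigon.**
$$y^sy_s=p_{[\nu(s)]},\qquad y^sy_{s'}=0\quad(s\ne s').$$

**(W3) Skein.** With $\bar p_{ij}=1_{ij}-\sum_sy_sy^s$,
$$\bar c_{ii}\,\bar p_{ii}=\bar p_{ii},\qquad \bar c_{ji}\bar c_{ij}\,\bar p_{ij}=\bar p_{ij}\quad(i<j).$$

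**(W4) Zigzag.** If $j=i^*$, let $o\in S_{ij}$ be the word with $\nu(o)=0$, and put $\mathrm{ev}=d_{\omega_i}t_{\omega_i}^{-1}\,y^oc_{ij}^{-1}$. Then
$$(1_i\otimes\mathrm{ev})(y_o\otimes1_i)=1_i,\qquad(\mathrm{ev}\otimes1_j)(1_j\otimes y_o)=1_j.$$

**(W5) Ladder.** If $\nu(s)=\nu(s')$ and $s$ has at least two letters, then
$$p\,(1_i\otimes\mathcal L_s)(y_{s'}\otimes1_s)=\delta_{ss'}\,p$$
as morphisms $[\nu(s)]\,s\to[\nu(s)+\operatorname{wt}s]$.

This completes the definition. By (W1), $\theta$ is natural, so $\mathbf{Web}(\mathfrak g)$ is balanced. By (W4) it is rigid, and $i^*$ is dual to $i$.

**Example: $\mathfrak{so}_8$.** Label the central node $0$ and let $\{a,b,c\}=\{1,2,3\}$. The following 21 words specify the whole presentation. Words differing only by the order of adjacent nonzero letters are counted once.

| Set | Words $s$ | Weights $\nu(s)$ |
|---|---|---|
| $S_{aa}$ | $a,\ a0bc0a$ | $\omega_0,\ 0$ |
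| $S_{ab}$, $a<b$ | $b0a$ | $\omega_c$ |
| $S_{0a}$ | $a0,\ a0bc0$ | $\omega_b+\omega_c,\ \omega_a$ |
| $S_{00}$ | $0,\ 0230,\ 0130,\ 0120,\ 01230,\ 0123001230$ | $\omega_1+\omega_2+\omega_3,\ 2\omega_1,\ 2\omega_2,\ 2\omega_3,\ \omega_0,\ 0$ |

## 3. Solving the relations in representations

Interpret a word $w$ as the corresponding tensor product of the $L_i$. Then $\theta_w$ is the twist, and $p_w$ is the projection onto the top summand $L(\operatorname{wt}w)$. Let $v_w$ be the tensor product of the highest weight vectors, and let $\operatorname{top}(x)$ be the coefficient of $v_w$ in $x$.

For each $k$, fix a nonzero homomorphism
$$m_k:L_k\otimes L_k\to L(2\omega_k-\alpha_k)\subset[2\omega_k-\alpha_k].$$
It is unique up to a scalar.

**Lemma 3.1.** *Let $s=k_1\cdots k_n$ satisfy $F_sv_j\ne0$. Then all rungs of $\mathcal L_s$ are defined, and there is $a_s\in\Bbbk^\times$ such that*
$$\operatorname{top}\mathcal L_s(x\otimes v_s)=a_s\operatorname{top}(E_{k_1}\cdots E_{k_n}x)\qquad(x\in L_j).$$

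*Proof.* First consider one rung. We claim that $\operatorname{top}r_{\lambda,k}(x\otimes v_k)$ is a fixed nonzero multiple of $\operatorname{top}(E_kx)$ for $x\in L(\lambda)$. Both functionals vanish outside weight $\lambda-\alpha_k$. That weight space is spanned by $F_kv_\lambda$, on which the second functional is nonzero.

For the first functional, write $v_\lambda=v'\otimes v_k$ in $[\lambda-\omega_k]\,k$. Since $m_k(v_k\otimes v_k)=0$,
$$(1\otimes m_k)(F_kv_\lambda\otimes v_k)=K_k^{-1}v'\otimes m_k(F_kv_k\otimes v_k).$$
This is nonzero, because the kernel of $m_k$ in this weight is spanned by $F_kv_k\otimes v_k+q_k^{-1}v_k\otimes F_kv_k$. The claim follows.

Now induct on $n$, and write $s=s'k$. By (1), the map $g(x)=\mathcal L_{s'}(x\otimes v_{s'})\in L(\lambda)$ commutes with $E_k$ up to a nonzero scalar. Hence $\operatorname{top}(E_kg(x))$ is a nonzero multiple of $\operatorname{top}(E_{k_1}\cdots E_{k_n}x)$. The latter is the contravariant pairing of $x$ with $F_sv_j$, so it is not identically zero. Therefore $L(\lambda)_{\lambda-\alpha_k}\ne0$, which means $\lambda_k>0$. The claim now completes the induction. ∎

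For a commutative $\Bbbk$-algebra $R$, a *realisation over $R$* is a strict braided $\Bbbk$-linear functor $\mathbf{Web}(\mathfrak g)\to\mathbf{Fund}(\mathfrak g)\otimes R$ sending $i$ to $L_i$.

**Proposition 3.2.** *There is a realisation $\mathbf F$ over $\Bbbk$. For every realisation $\mathbf G$ over $R$, there is a homomorphism $z:\Lambda_r\to R^\times$ such that*
$$\mathbf G(f)=z(\operatorname{wt}w-\operatorname{wt}w')\,\mathbf F(f)$$
*for every diagram $f:w\to w'$.*

*Proof.* Relation (W1) says that $y_s$ and $y^s$ are maps from and to the top summand $L(\nu(s))$. By (5), relation (W2) says that the $y_s$ with $\nu(s)=\nu$ form a basis of $\operatorname{Hom}(L(\nu),L_i\otimes L_j)\otimes R$, with the $y^s$ as dual basis.

These conditions imply (W3), since $\bar p_{ij}$ is then the top projection. They also imply (W4). Indeed, $y_o$ is a coevaluation, and the corresponding evaluation $\mathrm{ev}'$ satisfies $t_{\omega_i}\mathrm{ev}'\,c_{ij}\,y_o=d_{\omega_i}$. Since $y^oy_o=1$, we get $\mathrm{ev}'=\mathrm{ev}$.

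It remains to solve (W5). With the $m_k$ fixed as above, any $y:L(\nu(s))\to L_i\otimes L_j$ satisfies
$$p\,(1\otimes\mathcal L_s)(y\otimes1)=a_s\operatorname{top}(E_{k_1}\cdots E_{k_n}x_y)\;p.$$
To see this, evaluate on the highest weight vector and use Lemma 3.1. By (2) and (4), the scalars on the right, for the $s$ with $\nu(s)=\nu$, form a basis of the linear functionals of $y$. So (W5) has exactly one solution, and this solution is a basis. This constructs $\mathbf F$.

For any realisation $\mathbf G$, relation (W2) gives $\mathbf G(m_k)=z(\alpha_k)\mathbf F(m_k)$ for some units $z(\alpha_k)$. Then $\mathcal L_s$ is rescaled by $z(\beta(s))$. Relations (W5) and (W2) force $y_s$ and $y^s$ to be rescaled by $z(-\beta(s))$ and $z(\beta(s))$ respectively. The formula therefore holds on generators, and hence on all diagrams. ∎

## 4. The quadratic fusion rules imply all fusion rules

**Lemma 4.1.** *Let $w$ be a word of weight $\lambda$. In $\mathbf{Web}(\mathfrak g)$, the clasp $p_w$ is idempotent and $\theta_wp_w=t_\lambda p_w$. Moreover, $1_w$ is a sum of morphisms $a\,p_{[\nu]}\,a'$ with $\nu\le\lambda$.*

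*Proof.* Induct on $\lambda$. Let $\mathcal I$ be the span of the morphisms that factor through words of weight $<\lambda$. If $u$ has weight $\nu<\lambda$, then $(x-t_\nu)f_\nu(x)$ annihilates $\theta_u$ by induction. This polynomial divides $f_\lambda$. By naturality of $\theta$, composition with $p_w$ therefore kills $\mathcal I$.

Work modulo $\mathcal I$ among the words of weight $\lambda$. Relation (W3) gives $\bar c_{ii}=1$ and $\bar c_{ji}\bar c_{ij}=1$ in every position. So any two normalised braids with the same source and target agree. Applied to the full twist, this gives $\theta_w\equiv t_\lambda$, because
$$\kappa(\lambda)=\sum_a\kappa(\omega_{i_a})+2\sum_{a<b}(\omega_{i_a},\omega_{i_b}).$$
Thus $\theta_w-t_\lambda$ and $1-p_w$ lie in $\mathcal I$, and both are killed by $p_w$. The last assertion follows by writing $1=p_w+(1-p_w)$, conjugating $p_w$ to $p_{[\lambda]}$ by a braid, and applying induction to $1-p_w$. ∎

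At this stage we do not know that closed webs are scalars. We therefore work over a ring.

**Definition 4.2.** Let $R$ be a commutative local $\Bbbk$-algebra. An additive $R$-linear balanced category is *of type $\mathfrak g$* if it has objects $P_\lambda$, for $\lambda\in\Lambda^+$, with $P_0=\mathbb 1$, such that:

- $\operatorname{End}(P_\lambda)=R$, and $\operatorname{Hom}(P_\lambda,P_\mu)=0$ for $\lambda\ne\mu$;
- every object is a finite direct sum of objects $P_\lambda$;
- $P_\lambda\otimes P_\mu$ has the same multiplicities as $L(\lambda)\otimes L(\mu)$.

It is *normalised* if $\theta_{P_\lambda}=t_\lambda$ and the braiding acts on $P_{2\omega_i}\subset P_{\omega_i}\otimes P_{\omega_i}$ by $q^{(\omega_i,\omega_i)}$.

The algebra $R_0=\operatorname{End}_{\mathbf{Web}}(\varnothing)$ is commutative. Since the category is braided, composition and tensor product are $R_0$-bilinear. Let $R$ be the localisation of $R_0$ at a maximal ideal $\mathfrak m$. Localise all morphism spaces at $\mathfrak m$, and let $\mathcal C_{\mathfrak m}$ be the additive idempotent completion. Let $P_\lambda$ be the image of $p_{[\lambda]}$.

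**Proposition 4.3.** *The category $\mathcal C_{\mathfrak m}$ is normalised of type $\mathfrak g$ over $R$.*

*Proof.* By (W1) and (W3), $\bar p_{ij}=p_{ij}$. So (W2) gives
$$P_{\omega_i}\otimes P_{\omega_j}\cong P_{\omega_i+\omega_j}\oplus\bigoplus_{s\in S_{ij}}P_{\nu(s)}.\tag{6}$$
The normalisation conditions follow from (W3) and Lemma 4.1.

*Finiteness.* By Lemma 4.1, every object $X$ is a summand of a finite sum of objects $P_\lambda$. Hence $X=\bigoplus_aX_a$, where $\theta$ acts on $X_a$ by $q^a$. Since $t_\lambda\ne1$ for $\lambda\ne0$, the object $X_0$ is a summand of some $\mathbb 1^{\oplus n}$. As $R$ is local, $X_0\cong\mathbb 1^{\oplus m}$ for some $m$.

Thus $\operatorname{Hom}(\mathbb 1,X)$ and $\operatorname{Hom}(X,\mathbb 1)$ are free of the same finite rank. By rigidity and the braiding, all morphism spaces are free of finite rank, and
$$\langle X,Y\rangle=\operatorname{rank}\operatorname{Hom}(X,Y)$$
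is a symmetric form on the rational split Grothendieck ring. Its radical is an ideal, by rigidity. Let $\mathcal K$ be the quotient ring, which is commutative.

*A second-order operator.* The operator $D[X]=\sum_aa[X_a]$ is self-adjoint, so it descends to $\mathcal K$. For any object $T$, take determinants of (3) acting on the free module $\operatorname{Hom}(T,X\otimes Y\otimes Z)$. Each determinant is a power of $q$. For example, that of $\theta_{12}$ is $q^{\langle T,D(XY)Z\rangle}$. Since $q$ is not a root of unity, we may compare exponents. As $T$ is arbitrary, we obtain in $\mathcal K$
$$D(xyz)=D(xy)z+D(xz)y+D(yz)x-D(x)yz-D(y)xz-D(z)xy.\tag{7}$$
The same argument in $\mathbf{Rep}$ gives (7) in the character ring $\mathbb Q[\chi_{\omega_i}:i\in I]$, with $D\chi_\lambda=\kappa(\lambda)\chi_\lambda$.

*Comparison with characters.* Let $\phi$ be the ring homomorphism from this polynomial ring to $\mathcal K$ with $\phi(\chi_{\omega_i})=[P_{\omega_i}]$. Put $M_\lambda=\prod_i\chi_{\omega_i}^{\lambda_i}$. We prove by induction on $(\lambda,\rho)$ that
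$$D\phi(M_\lambda)=\phi(DM_\lambda)\qquad\text{and}\qquad\phi(\chi_\lambda)=[P_\lambda].$$

The first equality is clear if $M_\lambda$ has degree at most 1. In degree 2, apply $D-\kappa(\lambda)$ to (5) and (6). This removes the top summands, and the others correspond under $\phi$ by induction. In degree at least 3, factor $M_\lambda$ into three nonconstant monomials and use (7) and induction.

Consequently $\phi$ intertwines $D$ on the span of the $M_\nu$ with $\nu\le\lambda$. This span is $D$-stable, being also the span of the $\chi_\nu$ with $\nu\le\lambda$. Choose a polynomial $h$ with $h(\kappa(\lambda))=1$ and $h(\kappa(\nu))=0$ for all dominant $\nu<\lambda$. Then
$$\phi(\chi_\lambda)=\phi(h(D)M_\lambda)=h(D)\phi(M_\lambda)=[P_\lambda],$$
where the last step uses Lemma 4.1. This completes the induction.

*Conclusion.* By (W4), $\langle\phi x,\phi y\rangle=\langle1,\phi(x^*y)\rangle$ for monomials $x,y$, and hence for all $x,y$. Here $x^*$ is the dual character. Also $\langle1,P_\nu\rangle=\delta_{\nu0}$. Therefore $\langle P_\lambda,P_\mu\rangle=\delta_{\lambda\mu}$, which gives the first condition of Definition 4.2. The second follows because finitely generated projective $R$-modules are free. The third follows because $\phi$ is multiplicative. ∎

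## 5. Reconstruction

**Theorem 5.1.** *Let $\mathcal C$ be a normalised category of type $\mathfrak g$ over $R$. There is an $R$-linear braided equivalence $\mathcal C\simeq\mathbf{Rep}\otimes R$ sending $P_\lambda$ to $L(\lambda)$.*

We may assume that $\mathcal C$ is strict. Put $V_i=P_{\omega_i}$.

### Step 1. Cartan products

A tensor word in the $V_i$ of weight $\lambda$ contains $P_\lambda$ exactly once. This top summand lies in the top summand of each adjacent pair of factors. So the relations $\bar c_{ii}=1$ and $\bar c_{ji}\bar c_{ij}=1$ hold on it. Normalised braids therefore identify the top summands of all words of weight $\lambda$ canonically, and we identify them with $P_\lambda$.

Concatenation of words now gives an inclusion and a projection
$$\iota:P_{\lambda+\eta}\to P_\lambda\otimes P_\eta,\qquad\pi:P_\lambda\otimes P_\eta\to P_{\lambda+\eta}.$$
They are coassociative and associative respectively, and satisfy
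$$\pi\iota=1,\qquad c\,\iota=q^{(\lambda,\eta)}\iota,\qquad\pi c=q^{(\lambda,\eta)}\pi.\tag{8}$$

For an object $X$ and $\mu\in\Lambda$, put
$$N_\mu(X)_\lambda=\operatorname{Hom}(P_{\lambda+\mu},P_\lambda\otimes X),\qquad N_\mu(X)=\bigoplus_{\lambda\in\Lambda^+}N_\mu(X)_\lambda,$$
where $P_{\lambda+\mu}=0$ if $\lambda+\mu$ is not dominant. The operators
$$e_\eta\varphi=(\pi\otimes1)(1_{P_\eta}\otimes\varphi)\iota$$
satisfy $e_\eta e_{\eta'}=e_{\eta+\eta'}$. They make $N_\mu(X)$ a graded module over the polynomial ring $R[\Lambda^+]$.

For $\varphi\in N_\mu(X)_\lambda$ and $\psi\in N_\nu(Y)_\eta$, define two elements of $N_{\mu+\nu}(X\otimes Y)_{\lambda+\eta}$:
$$\varphi*\psi=q^{-(\mu,\eta)}(\pi\otimes1\otimes1)(1\otimes c_{X,P_\eta}\otimes1)(\varphi\otimes\psi)\iota,$$
$$\varphi*'\psi=q^{(\mu,\eta)}(\pi\otimes1\otimes1)(1\otimes c_{P_\eta,X}^{-1}\otimes1)(\varphi\otimes\psi)\iota.$$
Both products are associative, by the hexagon axioms and the (co)associativity of $\pi$ and $\iota$.

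Regard $1_{P_\eta}$ as an element of $N_0(\mathbb 1)_\eta$. Then $1_{P_\eta}*\varphi=e_\eta\varphi$. By (8) and naturality we also have
$$\varphi*1_{P_\eta}=q^{-(\lambda+\mu,\eta)}(\pi\otimes1)\,c_{P_\lambda\otimes X,P_\eta}(\varphi\otimes1)\iota=e_\eta\varphi.$$
The same holds for $*'$. So both products are $R[\Lambda^+]$-bilinear.

Finally,
$$(1\otimes c_{X,Y})(\varphi*\psi)=q^{(\mu,\nu)}\,\psi*'\varphi.\tag{9}$$
To check this, substitute
$$(\psi\otimes\varphi)\iota=q^{-(\lambda+\mu,\eta+\nu)}(1\otimes c_{P_\lambda,Y}\otimes1)(c_{P_\lambda,P_\eta}\otimes c_{X,Y})(1\otimes c_{X,P_\eta}\otimes1)(\varphi\otimes\psi)\iota$$
into the definition of $\psi*'\varphi$, and use (8).

### Step 2. Stabilisation

**Lemma 5.2.** *Each $N_\mu(X)$ is a finitely generated $R[\Lambda^+]$-module.*

*Proof.* We may take $X=P_\xi$ and $\mu\le\xi$. Induct on the height of $\xi-\mu$, for all $\xi$ simultaneously. If $\mu=\xi$, the module is generated by $1_{P_\xi}$ in degree 0.

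Suppose $\mu<\xi$. For each $i$, decompose $V_i\otimes P_\xi$. For each inclusion $g:P_{\xi'}\to V_i\otimes P_\xi$ in this decomposition with $\xi'<\omega_i+\xi$, define
$$\Gamma_g:N_{\mu+\omega_i}(P_{\xi'})\to N_\mu(P_\xi),\qquad\varphi'\mapsto(\pi\otimes1)(1\otimes g)\varphi'.$$
This map raises degree by $\omega_i$, and it is $R[\Lambda^+]$-linear because $\pi$ is associative. Its source is finitely generated by induction, since $\xi'-\mu-\omega_i<\xi-\mu$. It suffices to show that the images of these finitely many maps span $N_\mu(P_\xi)$.

If $A$ is $P_\lambda$ or a word of weight $\lambda$, put $B_A=q^{-2(\lambda,\xi)}c_{P_\xi,A}\,c_{A,P_\xi}$. For $\varphi\in N_\mu(P_\xi)_\lambda$ we have
$$B_{P_\lambda}\varphi=(t_{\lambda+\mu}/t_{\lambda+\xi})\,\varphi,$$
and this scalar differs from 1. So $\varphi$ is a $\Bbbk$-multiple of $(B_{P_\lambda}-1)\varphi$.

Embed $P_\lambda$ as the top summand of a word $w$ of length $n$, with projection $\pi_w$. The hexagon axioms give $B_w=B_1\cdots B_n$, where each factor has the form
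$$B_a=(b^{-1}\otimes1)(1\otimes B_{V_i})(b\otimes1).$$
Here $b$ is a normalised braid moving one letter $i$ of $w$ to the right end. We have
$$B_w-1=\sum_a(B_a-1)B_{a+1}\cdots B_n.$$
The map $\pi_wb^{-1}$ is the top projection of the reordered word, so it factors through $\pi:P_{\lambda-\omega_i}\otimes V_i\to P_\lambda$. Also, $B_{V_i}-1$ vanishes on the top summand of $V_i\otimes P_\xi$, so it is a sum of maps factoring through the inclusions $g$. Hence $(B_{P_\lambda}-1)\varphi$ is a sum of elements $\Gamma_g(\varphi')$. ∎

Call $\lambda$ *large* if all its coordinates are sufficiently large for the objects under consideration. By Lemma 5.2, for large $\lambda$ all the maps
$$e_\eta:N_\mu(X)_\lambda\to N_\mu(X)_{\lambda+\eta}$$
are surjective. By (2), their source and target are free of the same rank, so they are bijective. Also by (2), only finitely many $\mu$ occur for a given $X$. Define
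$$H_\mu(X)=\varinjlim_\lambda N_\mu(X)_\lambda,\qquad H(X)=\bigoplus_\mu H_\mu(X).$$
Then $H$ is a functor to $\Lambda$-graded free $R$-modules of finite rank. We have $H(\mathbb 1)=R$, and $H(P_\lambda)$ has character $\chi_\lambda$.

### Step 3. The functor $H$ is monoidal

The products $*$ and $*'$ induce natural maps $J,J':H(X)\otimes_RH(Y)\to H(X\otimes Y)$.

**Lemma 5.3.** *The map $J$ is an isomorphism. Under it, for $x\in H_\mu(X)$ and $y\in H_\nu(Y)$,*
$$c(x\otimes y)\in q^{(\mu,\nu)}y\otimes x+\sum_{\beta>0}H_{\nu-\beta}(Y)\otimes H_{\mu+\beta}(X).\tag{10}$$

*Proof.* Decomposing $P_\zeta\otimes X$ shows that the composition $\varphi\bullet\psi=(\varphi\otimes1_Y)\psi$ gives an isomorphism
$$\bigoplus_{\mu+\nu=\tau}N_\mu(X)_\zeta\otimes N_\nu(Y)_{\zeta+\mu}\cong N_\tau(X\otimes Y)_\zeta.\tag{11}$$
Take $\varphi\in N_\mu(X)_\lambda$ and $\psi\in N_\nu(Y)_\eta$. Then $\varphi*\psi=(\Phi\otimes1)(1\otimes\psi)\iota$, where
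$$\Phi=q^{-(\mu,\eta)}(\pi\otimes1)(1\otimes c_{X,P_\eta})(\varphi\otimes1):P_{\lambda+\mu}\otimes P_\eta\to P_{\lambda+\eta}\otimes X.$$
Write the identity of $P_{\lambda+\mu}\otimes P_\eta$ as $\iota\pi$ plus projections onto summands $P_{\lambda+\eta+\mu'}$ with $\mu'<\mu$. Since $\Phi\iota=e_\eta\varphi$, we obtain
$$\varphi*\psi=(e_\eta\varphi)\bullet(e_{\lambda+\mu}\psi)+\big(\text{terms in summands of (11) with first weight }<\mu\big).$$
The same formula holds for $*'$.

For large $\lambda$ and $\eta$, the maps $e_\eta$ and $e_{\lambda+\mu}$ in this formula are bijective. Thus $J$ and $J'$ are block triangular, with the same invertible diagonal blocks. So both are invertible, and $J^{-1}J'-1$ strictly lowers the weight of the first factor. Now (9) gives (10). ∎

Since $*$ is associative, $(H,J)$ is a monoidal functor. We suppress $J$ from now on.

### Step 4. The quantum group acts on $H$

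By (10), we can write
$$\mathcal R:=\mathrm{flip}\circ c=q^\Omega\Big(1+\sum_{\beta>0}\Theta_\beta\Big)\quad\text{on }H(X)\otimes H(Y).$$
Here $q^\Omega$ acts in bidegree $(\mu,\nu)$ by $q^{(\mu,\nu)}$, and $\Theta_\beta$ is natural of bidegree $(\beta,-\beta)$.

Choose bases $v_i$ and $u_i$ of the rank one modules $H_{\omega_i}(V_i)$ and $H_{\omega_i-\alpha_i}(V_i)$. Put $h_i=q_i-q_i^{-1}$. Define natural operators $E_i,F_i$ on $H$, of degrees $\alpha_i$ and $-\alpha_i$, by
$$\Theta_{\alpha_i}(x\otimes v_i)=h_i\,E_ix\otimes u_i,\qquad\Theta_{\alpha_i}(u_i\otimes x)=h_i\,v_i\otimes F_ix.$$
Let $K_i$ act in weight $\mu$ by $q^{(\alpha_i,\mu)}$.

*Coproduct.* The hexagon axioms read $\mathcal R_{X\otimes Y,Z}=\mathcal R_{13}\mathcal R_{23}$ and $\mathcal R_{X,Y\otimes Z}=\mathcal R_{13}\mathcal R_{12}$. Write $\Theta=\Theta_{\alpha_i}$. Their components of degree $\alpha_i$ are
$$\Theta_{X\otimes Y,Z}=\Theta_{13}(1\otimes K_i\otimes1)+\Theta_{23},\qquad\Theta_{X,Y\otimes Z}=\Theta_{13}(1\otimes K_i^{-1}\otimes1)+\Theta_{12}.$$
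So $E_i$ and $F_i$ act on tensor products by (1).

*Normalisation.* Write $\omega=\omega_i$, $\alpha=\alpha_i$ and $F_iv_i=\epsilon u_i$. In the basis $v_i\otimes u_i,\ u_i\otimes v_i$, the braiding has matrix
$$q^{(\omega,\omega)}q_i^{-1}\begin{pmatrix}0&1\\1&h_i\epsilon\end{pmatrix}.$$
It acts by $q^{(\omega,\omega)}$ on the rank one direct summand $H_{2\omega-\alpha}(P_{2\omega})$. Hence $q_i^2-h_i\epsilon q_i-1=0$, so $\epsilon=1$. For $j\ne i$, the weight $\omega_i-\alpha_j$ does not occur in $H(V_i)$. Thus $F_jv_i=\delta_{ij}u_i$.

*Commutation.* Naturality of $F_j$ with respect to $c_{X,V_i}$ gives $\mathcal R\,\Delta(F_j)=\Delta^{\mathrm{op}}(F_j)\,\mathcal R$. Apply this to $x\otimes v_i$, with $x$ of weight $\mu$, and take the coefficient of $u_i$. With $A=h_iq^{(\mu+\alpha-\alpha_j,\,\omega-\alpha)}$, we get
$$A\,E_iF_jx+\delta_{ij}q^{(\mu,\omega-2\alpha)}x=A\,F_jE_ix+\delta_{ij}q^{(\mu,\omega)}x.$$
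This says $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})/h_i$.

*Serre relations.* These follow by the usual integrability argument. Let $i\ne j$ and $n=-\langle\alpha_j,\alpha_i^\vee\rangle$. Under the adjoint action of the $i$-th copy of $U_{q_i}(\mathfrak{sl}_2)$, the module $\operatorname{End}_RH(X)$ has finitely many weights. The vector $F_j$ has weight $n$, and $\operatorname{ad}(E_i)F_j=[E_i,F_j]K_i^{-1}=0$. Therefore $\operatorname{ad}(F_i)^{n+1}F_j=0$, which is the Serre relation for the $F$'s. The substitution $E\leftrightarrow F$, $K\leftrightarrow K^{-1}$ preserves the relations used in this argument, so the Serre relation for the $E$'s also holds.

### Step 5. Conclusion

We have lifted $H$ to a monoidal functor to $U_q(\mathfrak g)\otimes R$-modules. The module $H(P_\lambda)$ has finitely many weights, so it is locally finite over $U_q(\mathfrak g)$. It is therefore of the form $\bigoplus_\nu L(\nu)\otimes_\Bbbk M_\nu$. Each $M_\nu$ is a summand of a free $R$-module of finite rank, so it is free. Comparing characters gives $H(P_\lambda)\cong L(\lambda)\otimes R$. By Definition 4.2, $H$ is a monoidal equivalence onto $\mathbf{Rep}\otimes R$.

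By (10), the transported braiding agrees with the standard one on $v_\lambda\otimes L(\mu)$. This subspace generates $L(\lambda)\otimes L(\mu)$, so the two braidings are equal. This proves Theorem 5.1. ∎

## 6. Proof of Theorem A

Let $\mathbf F$ be the functor of Proposition 3.2. It is braided, preserves twists, and is surjective on objects.

*Fullness.* Let $f:\mathbf F(w)\to\mathbf F(w')$. Compose it on both sides with the decompositions of the identity from Lemma 4.1. It suffices to lift maps of the form $\mathbf F(p_{[\nu']})\,g\,\mathbf F(p_{[\nu]})$. By Schur's lemma, each of these is zero or a scalar multiple of $\mathbf F(p_{[\nu]})$.

*Faithfulness.* Suppose $\mathbf F(f)=0$, and let $\mathfrak m$ be a maximal ideal of $R_0$. Proposition 4.3 and Theorem 5.1 give braided functors
$$\mathbf{Web}(\mathfrak g)\longrightarrow\mathcal C_{\mathfrak m}\xrightarrow{\ \simeq\ }\mathbf{Rep}\otimes R.$$
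Use the monoidal structure to identify the image of each word with a tensor product of the $L_i$. The composite then becomes a realisation $\mathbf G$ over $R$. By Proposition 3.2, $\mathbf G(f)$ is a multiple of $\mathbf F(f)$, so it is zero.

Since the second functor is faithful, $f$ vanishes after localisation at $\mathfrak m$. This holds for every $\mathfrak m$, so $f=0$. ∎

## 7. Proof of Theorem B

We show that $\mathcal C$ becomes normalised after twisting. Put $V_i=P_{\omega_i}$.

Let $a_i$ be the braiding eigenvalue on the top summand of $V_i\otimes V_i$. Let $b_{ij}$ be the double braiding eigenvalue on the top summand of $V_i\otimes V_j$. For $\lambda,\mu\in\Lambda$, put
$$Q(\lambda)=\prod_ia_i^{\lambda_i^2}\prod_{i<j}b_{ij}^{\lambda_i\lambda_j},\qquad b(\lambda,\mu)=\prod_{i,j}b_{ij}^{\lambda_i\mu_j}.$$
Count crossings on the top summands of words, as in Step 1. For dominant weights, this shows:

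- the braiding acts on $P_{2\lambda}\subset P_\lambda\otimes P_\lambda$ by $Q(\lambda)$;
- the double braiding acts on $P_{\lambda+\mu}\subset P_\lambda\otimes P_\mu$ by $b(\lambda,\mu)$;
- the twist of $P_\lambda$ is $\vartheta(\lambda)=Q(\lambda)\chi(\lambda)$, for a character $\chi$ of $\Lambda$.

Extend $\vartheta$ to $\Lambda$ by this formula. Then $\vartheta(\lambda+\mu)=\vartheta(\lambda)\vartheta(\mu)b(\lambda,\mu)$.

Fix $i$, and write $\omega=\omega_i$, $\alpha=\alpha_i$, $V=V_i$, $\tau=\tau_i=b(\omega,\alpha)$ and $u=\vartheta(-\alpha)$. Each multiplicity below concerns a highest weight that differs from the top weight by a multiple of $\alpha$. It is therefore given by the Clebsch–Gordan rule for $\mathfrak{sl}_2$.

**(a) For $j\ne i$, we have $b(\omega_j,\alpha)=1$.** The space $\operatorname{Hom}(P_{2\omega+\omega_j-\alpha},V\otimes V\otimes V_j)$ is a line. On it, (3) reads
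$$\vartheta(2\omega+\omega_j-\alpha)\,\vartheta(\omega)^2\,\vartheta(\omega_j)=\vartheta(2\omega-\alpha)\,\vartheta(\omega+\omega_j)^2.$$
This simplifies to $b(2\omega-\alpha,\omega_j)=b(\omega,\omega_j)^2$, as required.

**(b) We have $u=1$, and $\tau$ is either 1 or not a root of unity.** For $n\ge1$, consider the two-dimensional space
$$\operatorname{Hom}(P_{(n+2)\omega-\alpha},P_{n\omega}\otimes V\otimes V).$$
Divide each operator in (3) by its value on the top summand $P_{(n+2)\omega}$. The resulting operators are diagonalisable. Each of $\theta_{12}$ and $\theta_{13}$ has eigenvalues $1$ and $u\tau^{-n-1}$, while $\theta_{23}$ has eigenvalues $1$ and $u\tau^{-2}$. Their product is the scalar $u\tau^{-n-2}$. Taking determinants gives $u^3=u^2$, so $u=1$.

If $\tau^{n+1}=1$, then $\theta_{12}=\theta_{13}=1$, so $\theta_{23}$ is the scalar $\tau^{-1}$. It has eigenvalue 1, so $\tau=1$.

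**(c) We have $Q(\alpha)=\tau$.** The space $\operatorname{Hom}(P_{4\omega-2\alpha},V^{\otimes4})$ is the sum of two lines. They come from $P_{2\omega}\otimes P_{2\omega}$ and from $P_{2\omega-\alpha}\otimes P_{2\omega-\alpha}$. Hence the braid generators $\sigma_1$ and $\sigma_3$ agree on this space, and
$$\sigma_2\sigma_1\sigma_3\sigma_2=\sigma_2\sigma_1^2\sigma_2$$
on it. On the second line, the left side acts by $Q(2\omega-\alpha)$. The right side is the double braiding of $P_{2\omega-\alpha}$ with the third factor $V$. Only the top summand of that product contributes, so it acts by $b(2\omega-\alpha,\omega)$. Thus $a_i^4Q(\alpha)\tau^{-2}=a_i^4\tau^{-1}$, as required.

**Twisting.** By (a), $b(\lambda,\alpha_i)=\tau_i^{\lambda_i}$. Choose $q$ with $q^2=\tau_i$ for a short simple root $\alpha_i$. Symmetry of $b$ along the edges of the Dynkin diagram gives $\tau_j=q^{(\alpha_j,\alpha_j)}$ for every $j$. Choose $q^{1/\ell}$, taking $q=q^{1/\ell}=1$ if $\tau_i=1$. Otherwise $q$ is not a root of unity, by (b).

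Consider the quadratic form $\gamma(\lambda)=Q(\lambda)q^{-(\lambda,\lambda)}$. Its bicharacter is trivial on $\Lambda\times\Lambda_r$, and $\gamma(\alpha_j)=1$ by (c). So $\gamma$ descends to $\Lambda/\Lambda_r$. After twisting $\mathcal C$ by $\gamma^{-1}$, we may assume that $Q(\lambda)=q^{(\lambda,\lambda)}$.

Now $u=1$ gives $\chi(\alpha_j)=Q(\alpha_j)=q^{(2\rho,\alpha_j)}$. Thus $\chi(\lambda)q^{-(2\rho,\lambda)}$ is a character of $\Lambda/\Lambda_r$. Dividing the twist by this character gives another balancing, for which $\mathcal C$ is normalised. If $q$ is not a root of unity, Theorem 5.1 with $R=\mathbb C$ finishes the proof.

**The case $q^{1/\ell}=1$.** Now $\theta=1$, so $\mathcal C$ is symmetric. Steps 1–3 of Section 5 used the hypothesis on $q$ only in Lemma 5.2. We reprove that lemma in this case.

By the fusion rules, the lengths of tensor powers in $\mathcal C$ grow at most exponentially. Deligne's theorem [D] therefore gives a faithful exact symmetric tensor functor from $\mathcal C$ to finite-dimensional super vector spaces. The ind-object $A=\bigoplus_\lambda P_\lambda$, with product $\pi$, is a commutative algebra generated by the $V_i$. Its image is a finitely generated supercommutative algebra. So $A\otimes X$ is a noetherian $A$-module.

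Let $M_\lambda\subset P_\lambda\otimes X$ be the sum of the $P_{\lambda+\mu'}$-isotypic components with $\mu'\le\mu$. Then $\bigoplus_\lambda M_\lambda$ is an $A$-submodule, so it is generated in finitely many degrees. Every copy of $P_{\eta+\lambda+\mu}$ in $P_\eta\otimes M_\lambda$ comes from the top summand of $P_\eta\otimes P_{\lambda+\mu}$. Hence $N_\mu(X)$ is generated in the same degrees, which proves Lemma 5.2.

So $H$ is again a monoidal functor to vector spaces. Since $*=*'$, identity (9) shows that it is symmetric. By Tannaka duality, $\mathcal C\simeq\operatorname{Rep}G'$ for a reductive group $G'$. This group is connected, because each nontrivial simple object generates infinitely many simple objects.

Finally, an isomorphism between the Grothendieck semirings of connected reductive complex groups is induced by an isomorphism of the groups [KLV]. Hence $G'$ is the simply connected group with Lie algebra $\mathfrak g$, compatibly with the labels. ∎
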